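\documentclass[12pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ru}{\mathcal{R}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\tp}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\gm}{\gamma}

\newtheorem{thm}{Theorem}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
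\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{parag}{}[section]

\begin{document}
\title{Universal S-matrix and twisted Yangians of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every involution of a complex simple Lie algebra we construct a universal solution of the reflection equation built on Drinfeld's R-matrix of the Yangian. Its coefficients generate the twisted Yangian, and it yields a reflection equation presentation of that algebra in any non-trivial finite dimensional module. On finite dimensional modules the solution is rational up to a central factor and has two meromorphic Borel sums.
\end{abstract}
\tableofcontents

\section{Introduction}
This paper has two aims. The first is to construct a universal solution of the reflection equation (RE) inside the Yangian $\Y=\Y(\g)$, for every complex simple Lie algebra $\g$ and every involution $\theta$ of $\g$. The second is to show that this solution accounts for all matrix solutions with invertible constant term, and to describe it analytically.

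Our model is Drinfeld's series $\Ru(z)\in(\Y\tp\Y)[[z^{-1}]]$. It gives rational solutions of the Yang--Baxter equation on irreducible modules and RTT presentations of $\Y$, \cite{D1,W}. On arbitrary finite dimensional modules it is the asymptotic expansion of two meromorphic functions, \cite{GTW}. The boundary counterpart of the Yang--Baxter equation, \cite{C,S}, is
\begin{equation}\label{RE}
\Ru_{12}(u-v)S_1(u)\Ru'_{12}(u+v)S_2(v)=S_2(v)\Ru'_{12}(u+v)S_1(u)\Ru_{12}(u-v),
\end{equation}
where $\Ru'$ is $\Ru$ with one leg twisted by an involution.

Mudrov \cite{Mu} derived an RE of this type, over a quasitriangular bialgebra, from the characteristic equation
$$
(\Delta\tp\id)(S)=S_1\Ru'_{12}S_2 .
$$
His main results are that its solutions, the universal S-matrices, correspond to homomorphisms out of the RE algebra and intertwine two coactions, \cite[Propositions 4 and 31, Theorem 11]{Mu}. They do not apply to the Yangian directly. It is not quasitriangular, and passing to a double produces an RE algebra without characters, \cite[Proposition 21]{Mu}. To reach the two twisted Yangians of Olshanski, Mudrov therefore used an auxiliary bialgebra assembled from tensor powers of the vector representation of $\mathfrak{gl}_N$.

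We show that no auxiliary bialgebra, and no restriction on $(\g,\theta)$, is needed once the characteristic equation is expanded at $z=\infty$. It then has a canonical solution $\Kc(z)\in\Y[[z^{-1}]]$ (Theorem \ref{th:K}). The series
$$
\Sc(z)=\Ru'(z)\,\Kc_1(z)\,\Ru(z)
$$
has coefficients in the twisted Yangian $\B\subset\Y$. Solutions with coefficients in an algebra $\A$ that are compatible with spectral shifts are exactly the images of $\Sc(z)$ under homomorphisms $\B\to\A$ (Theorem \ref{th:univ}), and they are intertwiners (Theorem \ref{th:int}).

The same series controls the matrix equation. For any finite dimensional $\Y$-module with non-trivial action of $\g$, the algebra defined by (\ref{RE}) is the tensor product of $\B$ and a polynomial algebra (Theorem \ref{th:matrix}). This leads to the complete list of numerical solutions with invertible constant term on irreducible modules (Corollary \ref{cor:num}). On a pair of finite dimensional modules over $\Y$ and $\B$, the series $\Sc(z)$ is a rational function times a central series (Theorem \ref{th:rat}). It diverges in general, but it has two Borel sums, which are meromorphic on $\C$ and obey all its identities (Theorem \ref{th:mero}).

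Let us place these results among the known ones. RE presentations of twisted Yangians were available for classical $\g$ in the vector representation, \cite{MNO,MR,GR}. For general symmetric pairs the algebra $\B$ was introduced through generators in \cite{DMS,Mac,BR}, and rational K-matrices were computed case by case in \cite{DMS,Mac}. Lu \cite{Lu} recently proved the PBW theorem for all pairs, classified the coideal subalgebras of this kind, and constructed their characters. Thus the PBW property and the characters of $\B$ are not new, although we obtain them by a different route. Gombor \cite{G}, see also \cite{BS}, showed that an invertible constant term of a K-matrix determines an involution. He also proved uniqueness, up to a scalar and at most one parameter, on modules irreducible over $\g$. To our knowledge, neither a universal K-matrix of the Yangian nor a general existence theorem for rational K-matrices was known.

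Universal solutions are well developed for $q$-deformed enveloping algebras, \cite{DKM,BW,BK,Ko,AV1,AV3}, where the modern constructions start from a coideal subalgebra. They give trigonometric K-matrices on irreducible modules, \cite{AV2}. Meromorphicity on arbitrary finite dimensional modules is stated as open in that setting in \cite{ALPV}. Our argument runs in the opposite direction: we solve the characteristic equation first and read off the coideal subalgebra from the solution.

The material is arranged as follows. Section \ref{Sec:Y} fixes the facts about $\Y$ that we use. The series $\Kc$ and $\Sc$ are constructed in Section \ref{Sec:K}. Section \ref{Sec:B} identifies their algebra of coefficients, and Section \ref{Sec:M} treats the matrix equation. Rationality and summation occupy Section \ref{Sec:An}. In Section \ref{Sec:O} we return to Olshanski's algebras.

\section{Preliminaries on the Yangian}\label{Sec:Y}
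\begin{parag}{\bf The Hopf algebra $\Y$.}
Algebras and their homomorphisms are unital and over $\C$. Equip $\g$ with a positive multiple of the Killing form. Fix $\theta\in\Aut(\g)$ with $\theta^2=\id$, possibly $\theta=\id$, and let $\g=\kk\oplus\pp$ be the decomposition into the $+1$ and $-1$ eigenspaces. Choose an orthonormal basis $\{x_i\}$ of eigenvectors of $\theta$ and put
$$
\Omega=\sum_i x_i\tp x_i=\Omega_\kk+\Omega_\pp,\qquad \Omega'=\Omega_\kk-\Omega_\pp,\qquad C=\sum_i x_i^2=C_\kk+C_\pp .
$$
Denote by $4\kappa>0$ the eigenvalue of $C$ in the adjoint representation.

The Yangian \cite{D1} is generated by its subalgebra $\U(\g)$ and a copy $J(\g)$ of the adjoint representation. It is a Hopf algebra with counit $\ve$ and antipode $\gm$, in which $\g$ is primitive and
$$
\Delta J(x)=J(x)\tp1+1\tp J(x)+\tfrac12[x\tp1,\Omega],\qquad \gm J(x)=-J(x)+\kappa x .
$$
Setting $\deg x=0$, $\deg J(x)=1$ gives a filtration $F_n\Y$ with $F_{-1}\Y=0$. By the PBW theorem, see \cite{GRW}, $\gr\,\Y=\U(\g[t])$ as a graded Hopf algebra. The leading term of an element in $\gr\,\Y$ is called its symbol; the symbol of $J(x)$ is $xt$.

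The derivation $\partial\colon x\mapsto0$, $J(x)\mapsto x$ lowers the degree by one and induces $d/dt$ on symbols. The shifts $T_a=e^{a\partial}$ are Hopf automorphisms. For a $\Y$-module $V$ we write $V(a)$ for its pullback along $T_a$. Put $\delta(y)=\Delta(y)-y\tp1-1\tp y$.
\begin{lemma}\label{prim}
If $y\in\Y$ has degree $d$ and $\delta(y)\in F_{d-1}(\Y\tp\Y)$, then the symbol of $y$ lies in $\g t^d$. If $\delta(y)=0$ and $\partial y=0$, then $y\in\g$.
\end{lemma}
\begin{proof}
The symbol is primitive in $\U(\g[t])$, and $d/dt$ is injective on $\g t^d$ for $d>0$.
\end{proof}
\end{parag}

\begin{parag}{\bf Drinfeld's R-matrix.}
Subscripts mark tensor legs, and $X^{(n)}$ is the term of a series $X(z)$ at $z^{-n}$. We use Drinfeld's theorem \cite[Theorem 3]{D1} in the conventions of \cite{GTW}, where a proof is given. There is a unique series $\Ru(z)\in1+z^{-1}(\Y\tp\Y)[[z^{-1}]]$ such that
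\begin{gather}
\Ru(z)\,(T_z\tp\id)\Delta(y)=(T_z\tp\id)\Delta^{op}(y)\,\Ru(z),\qquad y\in\Y,\label{Rint}\\
(\Delta\tp\id)\Ru=\Ru_{13}\Ru_{23},\qquad(\id\tp\Delta)\Ru=\Ru_{13}\Ru_{12}.\label{hex}
\end{gather}
It satisfies $\Ru_{21}(z)=\Ru(-z)^{-1}$ and $(T_a\tp T_b)\Ru(z)=\Ru(z+a-b)$, and
\begin{equation}\label{R12}
\Ru^{(1)}=\Omega,\qquad\Ru^{(2)}=\tfrac12\Omega^2+\sum_i\bigl(x_i\tp J(x_i)-J(x_i)\tp x_i\bigr).
\end{equation}
As usual, (\ref{hex}) gives $(\gm\tp\id)\Ru=\Ru^{-1}$ and $(\gm\tp\gm)\Ru=\Ru$.
\begin{lemma}\label{symb}
The element $\Ru^{(n+1)}$ lies in $\Y\tp F_n\Y$, and its class in $\Y\tp\gr_n\Y$ is $\sum_ix_i\tp x_it^n$.
\end{lemma}
\begin{proof}
This holds for $n=0$. Let $n\geq1$ and argue by induction. The element $(\id\tp\partial)\Ru^{(n+1)}=n\Ru^{(n)}$ has degree exactly $n-1$ in the second leg. So the degree $d$ of $\Ru^{(n+1)}$ in that leg is at least $n$. By (\ref{hex}), $(\id\tp\delta)\Ru^{(n+1)}\in\Y\tp F_{n-1}(\Y\tp\Y)$. By Lemma \ref{prim}, the class of $\Ru^{(n+1)}$ in $\Y\tp\gr_d\Y$ lies in $\Y\tp\g t^d$, where $d/dt$ is injective. Hence $d=n$, and the class is as stated.
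\end{proof}
\end{parag}

\begin{parag}{\bf Two involutions.}
Every $\alpha\in\Aut(\g)$ extends to a Hopf automorphism of $\Y$ by $J(x)\mapsto J(\alpha x)$, and $(\alpha\tp\alpha)\Ru=\Ru$ by uniqueness. In each of Drinfeld's defining relations all terms have the same parity in $J$. Hence $x\mapsto x$, $J(x)\mapsto-J(x)$ defines an algebra automorphism $\sigma$, which reverses the coproduct. Put $\psi=\theta\sigma$ and $\varpi=\gm T_\kappa$, so that
$$
\psi\colon\ x\mapsto\theta x,\quad J(x)\mapsto-J(\theta x);\qquad\qquad
\varpi\colon\ x\mapsto-x,\quad J(x)\mapsto-J(x).
$$
These are commuting involutions, and both reverse the coproduct. The map $\psi$ preserves the product, while $\varpi$ reverses it. Moreover, $\psi T_a=T_{-a}\psi$ and $\varpi T_a=T_a\varpi$.

The series $(\psi\tp\psi)\Ru(-z)^{-1}$ satisfies (\ref{Rint}) and (\ref{hex}). Therefore
$$
(\psi\tp\psi)\Ru(z)=\Ru(-z)^{-1}=\Ru_{21}(z).
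$$
Also $(\varpi\tp\varpi)\Ru=\Ru$. Define
$$
\Ru'(z)=(\id\tp\psi)\Ru(z)=1+\Omega'z^{-1}+\dots
$$
The preceding identities give
\begin{gather}
\Ru'_{21}=\Ru'=(\varpi\tp\varpi)\Ru',\qquad(\psi\tp\psi)\Ru'(-z)=\Ru'(z)^{-1},\label{R'sym}\\
(\Delta\tp\id)\Ru'=\Ru'_{13}\Ru'_{23},\quad(\id\tp\Delta)\Ru'=\Ru'_{12}\Ru'_{13},\quad(T_a\tp T_b)\Ru'(z)=\Ru'(z+a+b).\label{R'hex}
\end{gather}
To compare with \cite{Mu}, note that $\tau=\psi\gm$ is an involutive anti-algebra and coalgebra automorphism, and $\Ru'(z)=(\tau\tp\id)\Ru(-z)$.
\end{parag}

\begin{parag}{\bf Two spectral parameters.}\label{two}
For an algebra $H$, let $H\{u,v\}$ be the algebra of formal sums $\sum_{d\geq d_0}f_d$, where $f_d\in H\tp\C(u,v)$ is homogeneous of degree $-d$. Equation (\ref{RE}) is understood in such an algebra. A homogeneous rational function vanishes if and only if its Laurent expansion in $v/u$, or in $(u-v)/v$, does. So an identity in $H\{u,v\}$ is equivalent to either expansion of it.

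For example, applying (\ref{Rint}) with $z=u-v$ to the first leg of $\Ru(v)$ gives
$$
\Ru_{12}(u-v)\Ru_{13}(u)\Ru_{23}(v)=\Ru_{23}(v)\Ru_{13}(u)\Ru_{12}(u-v)
$$
in $\Y^{\tp3}\{u,v\}$. Here we may set $u=2z$, $v=z$. Renaming the legs $1,2,3$ as $1,0,2$ and applying $\psi$ to the last one, we get
\begin{equation}\label{mixed}
\Ru_{10}(z)\Ru'_{12}(2z)\Ru'_{20}(z)=\Ru'_{20}(z)\Ru'_{12}(2z)\Ru_{10}(z).
\end{equation}
\end{parag}

\section{Universal solution of the reflection equation}\label{Sec:K}
\begin{parag}{\bf Characteristic equation.}
The next definition is the spectral form of \cite[Definition 3]{Mu}.
\begin{definition}
An \emph{S-matrix over} an algebra $\A$ is a series $S(z)\in1+z^{-1}(\Y\tp\A)[[z^{-1}]]$ such that
\begin{gather}
(\Delta\tp\id)S(z)=S_1(z)\Ru'_{12}(2z)S_2(z),\label{char}\\
(T_a\tp\id)S(z)=S(z+a),\qquad a\in\C.\label{cov}
\end{gather}
\end{definition}
In (\ref{char}) the subscripts refer to the copies of $\Y$. Applying $\ve\tp\ve$ to (\ref{char}) shows that $(\ve\tp\id)S$ is an invertible idempotent, hence equals $1$. By the \emph{coefficients} of a series with terms in $H\tp\A$ we mean the images of its terms under the maps $\lambda\tp\id$, $\lambda\in H^*$.
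\begin{propn}\label{p:RE}
Every S-matrix satisfies (\ref{RE}).
\end{propn}
\begin{proof}
By (\ref{R'sym})--(\ref{cov}), the maps $(T_w\tp\id)\Delta$ and $(T_w\tp\id)\Delta^{op}$, applied to the first leg of $S(v)$, give
$$
S_1(v+w)\Ru'_{12}(2v+w)S_2(v)\qquad\mbox{and}\qquad S_2(v)\Ru'_{12}(2v+w)S_1(v+w).
$$
Now use (\ref{Rint}) with $z=w=u-v$, and Section \ref{two}.
\end{proof}
\end{parag}

\begin{parag}{\bf Universal K-matrix.}
We solve (\ref{char}) term by term. The obstructions are removed by a symmetry, in the spirit of Drinfeld's treatment of associators in \cite{D2}. Call $h\in\Y\tp\Y$ a cocycle if
$$
(\Delta\tp\id)h+h\tp1=(\id\tp\Delta)h+1\tp h .
$$
Every $\delta(y)$ is a cocycle. Put $h^*=(\varpi\tp\varpi)(h_{21})$; then $\delta(y)^*=\delta(\varpi y)$.
\begin{lemma}\label{coh}
For each cocycle $h$ with $h^*=h$ there is a unique $y\in\Y$ with $\varpi y=y$ and $\delta(y)=h$.
\end{lemma}
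\begin{proof}
The involution induced by $\varpi$ on $\U(\g[t])$ equals $-1$ on $\g[t]$. If $\delta(y)=0$ and $\varpi y=y$, the symbol of $y$ lies in $\g[t]$ and is $\varpi$-invariant. So $y=0$, which proves uniqueness.

For existence we use induction on the degree $d$ of $h$. In the enveloping algebra of a Lie algebra $\mathfrak a$, every cocycle has the form $\delta(y)+w$ with $w\in\Lambda^2\mathfrak a$, \cite[Proposition 2.2]{D2}. Write the symbol of $h$ as $\bar h=\delta(\bar y)+w$, with $\bar y$ and $w\in\Lambda^2\g[t]$ homogeneous of degree $d$. Since $w^*=-w$, we have
$$
\bar h=\tfrac12(\bar h+\bar h^*)=\delta\bigl(\tfrac12(\bar y+\varpi\bar y)\bigr).
$$
Lift $\frac12(\bar y+\varpi\bar y)$ to a $\varpi$-invariant $y\in F_d\Y$. Then $h-\delta(y)$ is a $*$-invariant cocycle of smaller degree.
\end{proof}
\begin{thm}\label{th:K}
There is a unique series $\Kc(z)\in1+z^{-1}\Y[[z^{-1}]]$ such that
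$$
\Delta\Kc(z)=\Kc_1(z)\Ru'(2z)\Kc_2(z),\qquad\varpi\Kc(z)=\Kc(z).
$$
It is an S-matrix over $\C$. Moreover, $\Kc^{(1)}=\frac14(C_\kk-C_\pp)$ and $\Kc(z)\,\psi(\Kc(-z))=1$.
\end{thm}
\begin{proof}
Suppose that $P=1+\sum_{0<j<n}\Kc^{(j)}z^{-j}$ is $\varpi$-invariant and
$$
P_1\Ru'(2z)P_2-\Delta P=hz^{-n}+O(z^{-n-1}).
$$
For $n=1$ this holds with $P=1$ and $h=\frac12\Omega'$. By (\ref{R'sym}), both terms on the left are $*$-invariant, so $h^*=h$. With all $\Ru'$ taken at $2z$, put
$$
W=P_1\Ru'_{12}P_2\Ru'_{13}\Ru'_{23}P_3=P_1\Ru'_{12}\Ru'_{13}P_2\Ru'_{23}P_3 .
$$
Using (\ref{R'hex}) we find, modulo $z^{-n-1}$,
\begin{align*}
(\Delta\tp\id)\Delta P&=W-\bigl((\Delta\tp\id)h+h\tp1\bigr)z^{-n},\\
(\id\tp\Delta)\Delta P&=W-\bigl((\id\tp\Delta)h+1\tp h\bigr)z^{-n}.
\end{align*}
By coassociativity, $h$ is a cocycle. Adding $yz^{-n}$ to $P$ replaces $h$ with $h-\delta(y)$. Hence Lemma \ref{coh} provides exactly one admissible $\Kc^{(n)}$. For $n=1$ it is $\frac14(C_\kk-C_\pp)$.

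By (\ref{R'sym}) and (\ref{R'hex}), the series $T_a\Kc(z-a)$ and $\psi(\Kc(-z))^{-1}$ satisfy both defining conditions. So they are equal to $\Kc(z)$.
\end{proof}
\begin{remark}
The recursion is explicit. Let $m$ be the multiplication of $\Y$. Applying $m(\id\tp\gm)$ to $\delta(\Kc^{(n)})=h$ and using $\gm=T_{-\kappa}\varpi$, we obtain
$$
\Kc^{(n)}=-(\id+T_{-\kappa})^{-1}\,m(\id\tp\gm)(h).
$$
The inverse exists because $\partial$ is locally nilpotent.
\end{remark}
\end{parag}

\begin{parag}{\bf Universal S-matrix.}
Following Sklyanin's dressing procedure \cite{S}, cf.\ \cite{Mu,Ko,AV3}, we set
$$
\Sc(z)=\Ru'(z)\,\Kc_1(z)\,\Ru(z)\in(\Y\tp\Y)[[z^{-1}]].
$$
Let $\B\subset\Y$ be the subalgebra generated by the coefficients of $\Sc(z)$.
\begin{propn}\label{p:S}
The series $\Sc(z)$ is an S-matrix over $\B$. It satisfies
\begin{equation}\label{coact}
(\id\tp\Delta)\Sc(z)=\Ru'_{12}(z)\Sc_{13}(z)\Ru_{12}(z),\qquad\Sc(z)\,(\psi\tp\id)\Sc(-z)=1 .
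\end{equation}
In particular, $\Delta(\B)\subset\Y\tp\B$.
\end{propn}
\begin{proof}
Each of the three factors obeys (\ref{cov}). Label the coefficient leg by $0$. Then
$$
(\Delta\tp\id)\Sc=\Ru'_{10}\Kc_1\cdot\Ru'_{20}\Ru'_{12}(2z)\Ru_{10}\cdot\Kc_2\Ru_{20},
$$
and (\ref{mixed}) turns this into (\ref{char}). The first identity in (\ref{coact}) follows from (\ref{hex}) and (\ref{R'hex}). For the second, observe that $\psi\tp\id$ sends $\Ru'(-z)$, $\Kc_1(-z)$, $\Ru(-z)$ to $\Ru(z)^{-1}$, $\Kc_1(z)^{-1}$, $\Ru'(z)^{-1}$, respectively.
\end{proof}
\end{parag}

\section{Twisted Yangian as the algebra of coefficients}\label{Sec:B}
\begin{parag}{\bf Ordered monomials.}\label{ord}
Let $H$ be either $\Y$ or $\End(V)$, where $V$ is a finite dimensional $\Y$-module with non-trivial action of $\g$. In the second case we keep the notation $\g$, $\Ru$, $\Ru'$, $\Kc$ for the images. Let $S(u)\in1+u^{-1}(H\tp\A)[[u^{-1}]]$ be a solution of (\ref{RE}) whose coefficients generate $\A$.

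Filter $\A$ by giving degree $n$ to the coefficients of $S^{(n+1)}$. Thus $F_n\A$ is spanned by products of total degree at most $n$, and $F_{-1}\A=0$. Put
$$
D^{(n)}=S^{(n+1)}-\Kc^{(n+1)}\tp1,\qquad n\geq0,
$$
and let $s^{(n)}\in H\tp\gr_n\A$ be the class of $D^{(n)}$. The coefficients of $s(u)=\sum_ns^{(n)}u^{-n-1}$ generate $\gr\,\A$.

Let $E\subset H$ be a finite dimensional subspace commuting with $\g$, with a basis $\{e_j\}$. Then $\g\cap E=0$. Extend the coordinates on $\g\oplus E$ in the basis $\{x_i,e_j\}$ to functionals $\lambda_i,\mu_j\in H^*$. Define
$$
b_{i,n}=(\lambda_i\tp\id)D^{(n)}\quad\mbox{whenever }\theta x_i=(-1)^nx_i,\qquad d_{j,n}=(\mu_j\tp\id)D^{(n)},
$$
and fix a total order on the labels of these elements.
\begin{lemma}\label{span}
If $s^{(n)}\in(\g\oplus E)\tp\gr_n\A$ for all $n$, then $\A$ is spanned by the ordered monomials in $b_{i,n}$ and $d_{j,n}$.
\end{lemma}
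\begin{proof}
Say that an element of $H\tp H\tp F_m\A$ times a homogeneous function of degree $-d$ has weight at most $m-d$. The four factors on the left of (\ref{RE}) have the form $1+a_k$, with $a_k$ of weight at most $-1$. On the right they occur in reverse order. Hence $\sum_{k<l}[a_k,a_l]$ has weight at most $-3$. Take its component of weight $-2$, and subtract the same identity for the solution $\Kc$. The result is
\begin{equation}\label{class}
[s_1(u),s_2(v)]+\frac{[\Omega,\,s_1(u)+s_2(v)]}{u-v}+\frac{[s_1(u)-s_2(v),\,\Omega']}{u+v}=0 .
\end{equation}
Each homogeneous component of (\ref{class}) is an identity of rational functions. The last two terms are linear in $s$. So the commutator of two coefficients of $s(u)$ is a linear combination of such coefficients.

Let $r^{(n)}$ be the $\g$-component of $s^{(n)}$. Since $E$ commutes with $\g$, the residue of (\ref{class}) at $v=-u$ gives
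$$
[r^{(n)}_1+(-1)^nr^{(n)}_2,\Omega']=0 .
$$
We have $[1\tp x,\Omega']=-[\theta x\tp1,\Omega']$ for $x\in\g$, and $[x\tp1,\Omega']=0$ only for $x=0$. Therefore $(\theta\tp\id)r^{(n)}=(-1)^nr^{(n)}$.

Thus the classes of $b_{i,n}$ and $d_{j,n}$ span all coefficients of $s(u)$. Their span is a Lie subalgebra of $\gr\,\A$ that generates $\gr\,\A$ as an associative algebra. So ordered monomials span $\gr\,\A$, and by induction on the degree they span $\A$.
\end{proof}
\end{parag}

\begin{parag}{\bf Universal property.}
Let $\g[t]^\theta=\kk[t^2]\oplus t\pp[t^2]$ be the twisted current algebra. We equip $\B$ with the filtration induced from $\Y$.
\begin{thm}\label{th:univ}
One has $\gr\,\B=\U(\g[t]^\theta)$. For every algebra $\A$, the assignment $\phi\mapsto(\id\tp\phi)\Sc(z)$ is a bijection from the set of homomorphisms $\B\to\A$ onto the set of S-matrices over $\A$.
\end{thm}
\begin{proof}
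Consider first an S-matrix $S$ over an algebra $\A$ generated by its coefficients. Take the terms of (\ref{char}) at $z^{-n-1}$ and subtract the corresponding identity for $\Kc$. This gives $(\delta\tp\id)D^{(n)}\in\Y\tp\Y\tp F_{n-1}\A$. By (\ref{cov}), we have $(\partial\tp\id)S^{(n+1)}=-nS^{(n)}$, and likewise for $\Kc$. So $(\partial\tp\id)D^{(n)}\in\Y\tp F_{n-1}\A$. By Lemma \ref{prim}, $s^{(n)}\in\g\tp\gr_n\A$. Proposition \ref{p:RE} and Lemma \ref{span} with $E=0$ now show that $\A$ is spanned by the ordered monomials in $b_{i,n}$.

Apply this to $\Sc$ and $\B$. By Lemma \ref{symb}, the element $\Sc^{(n+1)}-\Kc^{(n+1)}\tp1$ lies in $\Y\tp F_n\Y$ and has the class
\begin{equation}\label{Ssymb}
\sum_ix_i\tp\bigl(x_i+(-1)^n\theta x_i\bigr)t^n\in\Y\tp\gr_n\Y .
\end{equation}
Hence $b_{i,n}\in\B$ has the symbol $2x_it^n$, and these symbols form a basis of $\g[t]^\theta$. By the PBW theorem the ordered monomials are a basis of $\B$, and $\gr\,\B=\U(\g[t]^\theta)$.

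Now let $S$ be an S-matrix over any $\A$. The pair $(S,\Sc)$ is an S-matrix over $\A\times\B$. Let $\A'\subset\A\times\B$ be generated by its coefficients. The projection $\A'\to\B$ sends the spanning family of ordered monomials to a basis, so it is an isomorphism. Its inverse, followed by the projection to $\A$, is a homomorphism $\phi$ with $(\id\tp\phi)\Sc=S$. It is unique because the coefficients of $\Sc$ generate $\B$. Conversely, a homomorphic image of $\Sc$ is clearly an S-matrix.
\end{proof}
The next statement identifies $\B$ with the twisted Yangian of \cite{DMS,Mac,BR}.
\begin{propn}\label{gens}
If $\theta\neq\id$, then $\B$ is generated by $\kk$ and the elements
$$
B(p)=J(p)+\tfrac14[p,C_\kk],\qquad p\in\pp .
$$
\end{propn}
\begin{proof}
We have $\Sc^{(1)}=\Kc^{(1)}\tp1+2\Omega_\kk$, so $\kk\subset\B$. Note that $\Kc^{(1)}=\frac12C_\kk-\frac14C$. By (\ref{R12}), the part of $\Sc^{(2)}-\Kc^{(2)}\tp1$ that is odd under $\theta\tp\id$ equals
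$$
2\sum_{x_i\in\pp}x_i\tp J(x_i)+[\Omega_\kk,\Omega_\pp]+\tfrac12[C_\kk\tp1,\Omega_\pp].
$$
As $\Omega_\pp$ commutes with $\Delta C_\kk=C_\kk\tp1+2\Omega_\kk+1\tp C_\kk$, this is $2\sum_{x_i\in\pp}x_i\tp B(x_i)$. So $B(\pp)\subset\B$. Simplicity of $\g$ gives $[\kk,\pp]=\pp$ and $[\pp,\pp]=\kk$. Hence $\kk$ and $\pp t$ generate $\g[t]^\theta$, and Theorem \ref{th:univ} applies.
\end{proof}
\end{parag}

\begin{parag}{\bf S-matrices as intertwiners.}
The following extends \cite[Theorem 11 and Proposition 33]{Mu} to all twisted Yangians.
\begin{thm}\label{th:int}
Let $S=(\id\tp\phi)\Sc$ be an S-matrix. Then for all $b\in\B$
\begin{equation}\label{Sint}
(T_z\psi\tp\phi)\Delta(b)\cdot S(z)=S(z)\cdot(T_z\tp\phi)\Delta(b).
\end{equation}
In particular, $T_z\psi(b)\,\Kc(z)=\Kc(z)\,T_z(b)$.
\end{thm}
\begin{proof}
By (\ref{coact}), the homomorphisms $(T_z\psi\tp\phi)\Delta$ and $(T_z\tp\phi)\Delta$, applied to the second leg of $\Sc(u)$, give
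\begin{equation}\label{images}
\Ru_{12}(u-z)S_1(u)\Ru'_{12}(u+z)\qquad\mbox{and}\qquad\Ru'_{12}(u+z)S_1(u)\Ru_{12}(u-z),
\end{equation}
both expanded in $z/u$. So (\ref{RE}) with $v=z$ states (\ref{Sint}) for the generators of $\B$. The last assertion is the case $\phi=\ve$.
\end{proof}
\end{parag}

\begin{parag}{\bf S-matrices with scalar coefficients.}
These correspond to the characters of $\B$. For the characters see also \cite{BR,Lu}; we include a short argument. Let $\z(\kk)$ be the center of $\kk$.
\begin{propn}\label{chars}
For each $\xi\in\z(\kk)$ there is a unique S-matrix $\Kc^{\theta,\xi}(z)$ over $\C$ whose term at $z^{-1}$ is $\Kc^{(1)}+\xi$. Every S-matrix over $\C$ is of this form.
\end{propn}
\begin{proof}
Since $\Sc^{(1)}=\Kc^{(1)}\tp1+2\Omega_\kk$, we must show that each character of $\kk$ extends uniquely to $\B$. All components of $\g[t]^\theta$ of positive degree lie in its derived algebra. By Theorem \ref{th:univ} and induction on the degree, the maximal commutative quotient of $\B$ is generated by the image of $\z(\kk)$. This settles the case $\z(\kk)=0$.

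Otherwise the pair is Hermitian, see \cite{H}. Then $\z(\kk)=\C h_0$, and $\kk$ is the maximal Levi subalgebra attached to a simple root $\beta$ that enters the highest root with coefficient one. Also $\pp=\pp_+\oplus\pp_-$, where the irreducible $\kk$-modules $\pp_\pm$ are spanned by positive and negative root vectors. The commutative quotient of $\B$ is a quotient of $\C[h_0]$. So it suffices to find characters with infinitely many values at $h_0$.

The irreducible $\g$-module $V$ with the fundamental highest weight $\omega$ attached to $\beta$ extends to a $\Y$-module, \cite[Theorem 7]{D1}, \cite[Section 12.1]{ChP}. Its highest vector $v$ spans a $\kk$-submodule. Given a character $\chi$ of $\B$, consider the $\B$-module $V(a)\tp\C_\chi$. Here $B(\pp_+)v=0$ for weight reasons. Let $f\in\pp_-$ be a root vector for $-\beta$. The weight $\omega-\beta$ has multiplicity one in $V$, so $B(f)v=(a+a_0)fv$ with $a_0$ independent of $a$. Take $a=-a_0$. The set of $p\in\pp$ with $B(p)v=0$ is $\kk$-stable, hence it is all of $\pp$.

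By Proposition \ref{gens}, $\C v$ is then a $\B$-module. Its character takes the value $\chi(h_0)+\omega(h_0)$ at $h_0$, and $\omega(h_0)\neq0$. Starting from $\chi=\ve$ and iterating, we obtain infinitely many values.
\end{proof}
\end{parag}

\section{Matrix reflection equation}\label{Sec:M}
\begin{parag}{\bf RE algebra of a module.}
Let $\rho\colon\Y\to\End(V)$ be a finite dimensional representation with $\rho(\g)\neq0$. We use the conventions of Section \ref{ord} with $H=\End(V)$ and $E=\End_\Y(V)$. Define $\X_V$ as the algebra generated by the matrix entries of the terms of a series $S(u)=1+\sum_{n\geq1}S^{(n)}u^{-n}$, subject to (\ref{RE}) on $V\tp V$.

The theorem below is the twisted analog of the RTT presentation of $\Y$ due to Drinfeld and Wendlandt \cite{D1,W}. The use of $\Ru^{(2)}$ in the next lemma follows the approach of \cite{W}.
\begin{lemma}\label{comm}
If $X\in\End(V)$ and $X_1+X_2$ commutes with $\Ru(w)$ on $V\tp V$, then $X\in\g\oplus E$.
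\end{lemma}
\begin{proof}
Commutation with $\Omega$ reads $\sum_i[x_i,X]\tp x_i=-\sum_ix_i\tp[x_i,X]$, whence $[\g,X]\subset\g$. Derivations of $\g$ are inner, and elements of $\g$ satisfy the hypothesis. So we may assume $[\g,X]=0$. Commutation with $\Ru^{(2)}$ now gives
$$
\sum_i[J(x_i),X]\tp x_i=\sum_ix_i\tp[J(x_i),X],
$$
whence $[J(x),X]\in\g$. For $y\in\g$ we have $\Tr([J(x),X]y)=\Tr(J(x)[X,y])=0$. The trace form is non-degenerate on $\g$, so $[J(x),X]=0$ and $X\in E$.
\end{proof}
Let $\Pc$ be the polynomial algebra in variables $q_{j,n}$, $n\geq0$, where $j$ labels the basis $\{e_j\}$ of $E$. Put $e(u)=1+\sum_{j,n}e_j\tp q_{j,n}u^{-n-1}$.
\begin{thm}\label{th:matrix}
The assignment $S(u)\mapsto e(u)\,(\rho\tp\id)\Sc(u)$ defines an algebra isomorphism $\X_V\to\B\tp\Pc$.
\end{thm}
\begin{proof}
The series $e_1(u)$ and $e_2(v)$ commute with each other and with the images of all factors in (\ref{RE}) written for $\Sc$. So the assignment is a homomorphism by Proposition \ref{p:RE}.

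Filter $\X_V$ as in Section \ref{ord}. In (\ref{RE}) put $u=v+w$ and expand in $w/v$. Modulo $F_{n-1}\X_V$, the term at $v^{-n-1}$ in each of the products $S_1(v+w)\Ru'(2v+w)S_2(v)$ and $S_2(v)\Ru'(2v+w)S_1(v+w)$ equals
$$
S^{(n+1)}_1+S^{(n+1)}_2+2^{-n-1}\Ru'^{(n+1)} .
$$
Subtracting the corresponding identity for $\Kc$, we get $[\Ru(w),s^{(n)}_1+s^{(n)}_2]=0$. By Lemmas \ref{comm} and \ref{span}, the ordered monomials in $b_{i,n}$ and $d_{j,n}$ span $\X_V$.

Filter $\B\tp\Pc$ by setting $\deg q_{j,n}=n$. By (\ref{Ssymb}), the images of $b_{i,n}$ and $d_{j,n}$ have the symbols $2x_it^n$ and $q_{j,n}$. By Theorem \ref{th:univ}, the spanning family of $\X_V$ therefore goes to a basis of $\B\tp\Pc$.
\end{proof}
\end{parag}

\begin{parag}{\bf Numerical solutions.}
We now allow any invertible constant term. The appearance of an involution in this situation is due to Gombor \cite{G}.
\begin{corollary}\label{cor:num}
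Let $V$ be irreducible of dimension greater than one, and let $X(u)\in\End(V)[[u^{-1}]]$ have an invertible constant term $G$. Then $X(u)$ solves (\ref{RE}) if and only if the following two conditions hold.

(a) There is $\alpha\in\Aut(\g)$ such that $(\alpha\theta)^2=\id$ and $G\rho(y)G^{-1}=\rho(\alpha y)$ for all $y\in\Y$.

(b) $X(u)=f(u)\,\rho\bigl(\Kc^{\alpha\theta,\xi}(u)\bigr)\,G$ for some $f\in1+u^{-1}\C[[u^{-1}]]$ and $\xi\in\z(\g^{\alpha\theta})$.
\end{corollary}
\begin{proof}
Suppose that $X$ is a solution. Put $u=v+w$ in (\ref{RE}) and take the term at $v^0$. It shows that $G\tp G$ commutes with $\Ru(w)$. Commutation with $\Omega$ implies that conjugation by $G$ preserves $\g$, and so defines $\alpha\in\Aut(\g)$. Put $L(x)=GJ(x)G^{-1}-J(\alpha x)$. Commutation with $\Ru^{(2)}$ gives
$$
\sum_iL(x_i)\tp\alpha x_i=\sum_i\alpha x_i\tp L(x_i),
$$
so $L(x)\in\g$. The invariant form $\Tr(J(x)y)$ on $\g$ is a multiple of the Killing form. Hence $\Tr(L(x)\,\alpha y)=0$ for all $y\in\g$, and $L=0$. Thus conjugation by $G$ implements $\alpha$ on $\rho(\Y)$.

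Whenever $G$ implements some $\alpha$, equation (\ref{RE}) for $X=\tilde XG$ is equivalent to the same equation for $\tilde X$, with $\Ru'$ replaced by $(\id\tp\theta\alpha^{-1}\sigma)\Ru$ on the left and by $(\id\tp\alpha\theta\sigma)\Ru$ on the right. Its component of degree $-1$ reads $(\id\tp\theta\alpha^{-1})\Omega=(\id\tp\alpha\theta)\Omega$, which means $(\alpha\theta)^2=\id$. Under this condition the equation for $\tilde X$ is (\ref{RE}) for the involution $\alpha\theta$. As $E=\C$, Theorem \ref{th:matrix} and Proposition \ref{chars} show that its solutions with constant term $1$ are exactly the series $f(u)\rho(\Kc^{\alpha\theta,\xi}(u))$.
\end{proof}
\end{parag}

\section{Rational and meromorphic S-matrices}\label{Sec:An}
In this section $V,W$ are finite dimensional $\Y$-modules and $M$ is a finite dimensional $\B$-module. The images of our series on these modules are denoted by $\Sc_{V,M}$, $\Ru_{V,W}$ and $\Ru'_{V,W}$. One-dimensional $M$ give the K-matrices $\Kc^{\theta,\xi}$ on $V$.

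\begin{parag}{\bf Generic density.}
Let $\rho\colon\Y\to\Lambda$ and $\phi\colon\B\to\A$ be epimorphisms onto finite dimensional algebras.
\begin{propn}\label{dense}
The elements $(\rho T_z\tp\phi)\Delta(b)$, $b\in\B$, span $\Lambda\tp\A\tp\C(z)$ over $\C(z)$. Likewise, the elements $(\rho T_z\tp\rho)\Delta(y)$, $y\in\Y$, span $\Lambda\tp\Lambda\tp\C(z)$.
\end{propn}
\begin{proof}
The first span is a $\C(z)$-subalgebra $N$. Its elements that are regular at infinity form a direct summand in the free module $\Lambda\tp\A\tp\mathcal O$, where $\mathcal O\subset\C(z)$ is the local ring at infinity. Their values at infinity therefore form a subalgebra $N_\infty\subset\Lambda\tp\A$ of dimension $\dim_{\C(z)}N$. This subalgebra is the common kernel of the values $\nu_0$ of those functionals $\nu(z)=\sum_{l\geq0}\nu_lz^{-l}\in(\Lambda\tp\A)^*\tp\mathcal O$ that vanish on $N$.

Take such a $\nu(z)$ and put $S=(\id\tp\phi)\Sc$. Then $\id\tp\nu(z)$ annihilates the second series in (\ref{images}), with $\rho$ applied to the second leg. Collecting the terms of total degree $-d$, we obtain the identity of rational functions
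$$
\sum_{i+j+k+l=d}\frac{(\id\tp\nu_l)\bigl(\Ru'^{(i)}_{12}S^{(j)}_{13}\Ru^{(k)}_{12}\bigr)}{z^l(u+z)^iu^j(u-z)^k}=0 .
$$
For $d\geq1$ only one summand can have a pole of order $d$ at $u=0$, and only one at $u=z$. Hence $\id\tp\nu_0$ annihilates $S^{(d)}_{13}$ and $\Ru^{(d)}_{12}$. So the coefficients of these elements lie in $N_\infty$. The former generate $1\tp\A$, and the latter generate $\Lambda\tp1$ by (\ref{R12}). Thus $N_\infty=\Lambda\tp\A$, as required.

The second assertion is proved in the same way, starting from the identity
$$
(\id\tp T_z\tp\id)(\id\tp\Delta)\Ru(u)=\Ru_{13}(u)\Ru_{12}(u-z).\qedhere
$$
\end{proof}
\begin{corollary}
For all but finitely many $a\in\C$, the algebras $\B$ and $\Y\tp\B$ have the same image in $\End(V(a)\tp M)$. In particular, if $V$ and $M$ are irreducible, then so is the $\B$-module $V(a)\tp M$.
\end{corollary}
\begin{proof}
Take for $\Lambda$ and $\A$ the images of $\Y$ and $\B$ in $\End(V)$ and $\End(M)$. A basis selected from the spanning set of Proposition \ref{dense} remains a basis at $z=a$, unless $a$ is a root of its determinant.
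\end{proof}
\end{parag}

\begin{parag}{\bf Rationality.}
For irreducible modules, the passage from generic irreducibility to rationality is classical, see \cite{D1,AV2}. Proposition \ref{dense} lets us drop irreducibility.
\begin{thm}\label{th:rat}
The image of $\Sc(z)$ in $(\Lambda\tp\A)[[z^{-1}]]$ has the form $c(z)Q(z)$. Here $Q(z)$ is rational with $Q(\infty)=1$, and all terms of the series $c(z)$ are central in $\Lambda\tp\A$. The same holds for the image of $\Ru(z)$ in $(\Lambda\tp\Lambda)[[z^{-1}]]$. In particular, if $V$ and $M$ are irreducible, then $\Sc_{V,M}(z)$ is a scalar series times a rational function.
\end{thm}
\begin{proof}
Let $S(z)$ be the image of $\Sc(z)$. The image of (\ref{Sint}) is a homogeneous linear system for $S(z)$, with finitely many unknowns and coefficients in $\C(z)$. Hence $S(z)=\sum_kf_k(z)Q_k(z)$ with rational solutions $Q_k$ and $f_k\in\C((z^{-1}))$. Truncating the $f_k$ far enough gives a rational solution $Q(z)=1+O(z^{-1})$. Then $c(z)=Q(z)^{-1}S(z)$ commutes with all $(\rho T_z\tp\phi)\Delta(b)$. By Proposition \ref{dense} it is central. For $\Ru$, use (\ref{Rint}) in place of (\ref{Sint}).
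\end{proof}
Consequently, every solution in Corollary \ref{cor:num} is proportional to a rational one.
\end{parag}

\begin{parag}{\bf Borel summation.}
The Borel transform of $f(z)=\sum_{n\geq0}f^{(n)}z^{-n}$ is $\hat f(\zeta)=\sum_{n\geq0}f^{(n+1)}\zeta^n/n!$. Call $f$ \emph{summable} if $\hat f$ converges near $0$, continues holomorphically to the two half-planes $\pm\mathrm{Re}\,\zeta>0$, and grows at most exponentially in their closed subsectors. The Borel sums
$$
f^\pm(z)=f^{(0)}+\int_0^{\pm\infty}e^{-z\zeta}\hat f(\zeta)\,d\zeta
$$
are then holomorphic for $\pm\mathrm{Re}\,z\gg0$ and have the asymptotic expansion $f$ as $\pm\mathrm{Re}\,z\to+\infty$.

We use the following standard facts, \cite[Chapter 5]{MS}. Summable series form an algebra that contains the convergent ones. This algebra is stable under the changes of variable $z\mapsto kz+a$, with $k$ real and non-zero. It is also stable under substitution of a series without constant term into a convergent power series. The maps $f\mapsto f^\pm$ are algebra homomorphisms and give the ordinary sum of a convergent series. They commute with the above operations, except that the two signs are interchanged when $k<0$.

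Call $f$ \emph{meromorphically summable} if, in addition, both sums extend meromorphically to $\C$. For series with values in a finite dimensional algebra these notions are understood coordinatewise. Meromorphic summability is preserved by products, by the above changes of variable, and by inversion of series with constant term $1$.
\begin{lemma}\label{diff}
Let $Z$ be a finite dimensional commutative algebra with an involutive automorphism $\iota$, and let $c(z)\in1+z^{-1}Z[[z^{-1}]]$. If $g(z)=c(z)\,\iota(c(z-\kappa))$ is meromorphically summable, then so is $c(z)$.
\end{lemma}
\begin{proof}
As $Z$ is a product of local algebras, $\log$ and $\exp$ in $Z$ reduce to the scalar functions and finite sums. So $h=\log g$ is summable. Split $h$ and $f=\log c$ into components $h_\eta$, $f_\eta$ on which $\iota=\eta=\pm1$. Then $f_\eta(z)+\eta f_\eta(z-\kappa)=h_\eta(z)$, that is,
$$
(1+\eta e^{\kappa\zeta})\,\hat f_\eta(\zeta)=\hat h_\eta(\zeta).
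$$
Thus the power series $\hat f_\eta$ is a quotient of convergent series, and so converges near $0$. The zeros of $1+\eta e^{\kappa\zeta}$ lie on the imaginary axis. Its reciprocal is bounded for $|\zeta|\geq1$ in each closed subsector of the two half-planes. Hence $f$ and $c=\exp f$ are summable.

The sums satisfy $c^\pm(z)\,\iota(c^\pm(z-\kappa))=g^\pm(z)$, and $g^\pm$ are generically invertible. This equation continues $c^+$ to the left, and $c^-$ to the right, over the whole plane.
\end{proof}
\end{parag}

\begin{parag}{\bf Meromorphic S-matrices.}
Write $V^\psi$ for the pullback of $V$ along $\psi$. The idea of extracting a difference equation from the crossing relation comes from the theory of R-matrices, \cite{FR,GTW}. Our crossing relation for $\Sc$ is the spectral form of \cite[Proposition 6]{Mu}.
\begin{thm}\label{th:mero}
For all finite dimensional $V$, $W$ and $M$, the series $\Sc_{V,M}(z)$, $\Ru_{V,W}(z)$ and $\Ru'_{V,W}(z)$ are meromorphically summable. The meromorphic functions $\Sc^\pm_{V,M}(z)$ are natural in $V$ and $M$, and satisfy
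\begin{gather*}
\Sc^\pm_{V\tp W,M}(z)=\Sc^\pm_{V,M}(z)\,\Ru'^\pm_{V,W}(2z)\,\Sc^\pm_{W,M}(z),\\
\Sc^\pm_{V(a),M}(z)=\Sc^\pm_{V,M}(z+a),\qquad\Sc^+_{V,M}(z)\,\Sc^-_{V^\psi,M}(-z)=1 .
\end{gather*}
Away from their poles they are $\B$-module maps $V(z)\tp M\to V^\psi(-z)\tp M$. They solve (\ref{RE}) on $V\tp W\tp M$, with $\Ru'^\pm$ of the same sign and with either sum of $\Ru$.
\end{thm}
\begin{proof}
Intersect the annihilator of $V\oplus W$ with its images under $\varpi$, $\psi$ and $\varpi\psi$. The quotient $\Lambda$ of $\Y$ by this ideal is finite dimensional, and $\varpi$, $\psi$ descend to it. Let $\A$ be the image of $\B$ in $\End(M)$. Note that $\varpi\tp\id$ restricts to an automorphism of the center of $\Lambda\tp\Lambda$, and of the center of $\Lambda\tp\A$.

Since $\gm=\varpi T_{-\kappa}$, the identity $(\gm\tp\id)\Ru=\Ru^{-1}$ reads
$$
\Ru(z)\,(\varpi\tp\id)\Ru(z-\kappa)=1 .
$$
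Substitute the factorization $\Ru=c_RQ_R$ in $\Lambda\tp\Lambda$ given by Theorem \ref{th:rat}. We find that $c_R(z)\,(\varpi\tp\id)c_R(z-\kappa)$ is rational. By Lemma \ref{diff}, $c_R$ is meromorphically summable. Hence so are the image of $\Ru$ and the image $c'Q'$ of $\Ru'$, where $c'=(\id\tp\psi)c_R$ is central and $Q'$ is rational.

Let $S=cQ$ be the image of $\Sc$ in $\Lambda\tp\A$. Define $\pi\colon\Lambda\tp\Lambda\tp\A\to\Lambda\tp\A$ by $\pi(y\tp y'\tp a)=y\varpi(y')\tp a$. Applying $m(\id\tp\gm)$ to the Yangian legs of (\ref{char}), we get
$$
\pi\bigl(S_1(z)\Ru'_{12}(2z-\kappa)S_2(z-\kappa)\bigr)=1 .
$$
For central $w$ one has $\pi(wX)=\pi(w)\pi(X)$. Therefore
$$
c(z)\cdot(\varpi\tp\id)c(z-\kappa)\cdot\pi\bigl(c'_{12}(2z-\kappa)\bigr)\cdot\pi\bigl(Q_1(z)Q'_{12}(2z-\kappa)Q_2(z-\kappa)\bigr)=1 .
$$
The last two factors are meromorphically summable and have constant term $1$. By Lemma \ref{diff}, $c$ is meromorphically summable, and so is $S$.

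Naturality and the identities (\ref{char}), (\ref{cov}), (\ref{coact}), (\ref{Sint}) pass to the sums by the properties of summation. In (\ref{Sint}) one first divides by a power of $z$. The identities (\ref{Rint}), (\ref{R'sym}) and (\ref{R'hex}) pass to the sums in the same way. In particular, for generic $w$, either sum of $\Ru_{V,W}(w)$ followed by the flip is a $\Y$-module map $V(w)\tp W\to W\tp V(w)$. Naturality of $\Sc^\pm(v)$ with respect to this map is (\ref{RE}) with $u=v+w$.
\end{proof}
\begin{remark}
Summation cannot be avoided. The series $\Ru_{V,W}(z)$ diverges in general, \cite{GTW}. On the other hand, $\Ru_{V,W^\psi}(2z)=\Kc_V(z)^{-1}\Kc_{V\tp W}(z)\Kc_W(z)^{-1}$. So $\Kc(z)$ diverges on some finite dimensional modules as well.
\end{remark}
\end{parag}

\section{Application to Olshanski's twisted Yangians}\label{Sec:O}
\begin{parag}{\bf The vector representation.}
Take $\g=\mathfrak{sl}_N$ with the trace form, so that $\kappa=N/2$. Let $\theta x=-x^t$, where $t$ is the transposition with respect to a symmetric or skew-symmetric form. Let $V=\C^N$ with $\rho(J(x))=0$, and let $P$ be the flip of $V\tp V$. Then $\Ru_{V,V}(z)$ is proportional to $z+P$. Since $\rho\tau=t\circ\rho T_{-\kappa}$, the series $\Ru'_{V,V}(z)$ is proportional to $z+\kappa-P^{t_1}$.

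In the variables $\tilde u=-u-N/4$ and $\tilde v=-v-N/4$, equation (\ref{RE}) becomes the RE with the matrices
$$
\tilde u-\tilde v-P\qquad\mbox{and}\qquad-(\tilde u+\tilde v)-P^{t_1}.
$$
So $\X_V$ is the extended twisted Yangian of \cite{MNO,Mu}, and Theorem \ref{th:matrix} specializes to its known tensor decomposition. By (\ref{char}) and (\ref{cov}), the value of $\Sc$ on a tensor product of $k$ shifted copies of $V$ is, up to scalar factors, the $k$-th component of Mudrov's fused S-matrix \cite[Proposition 28 and Section 6.3]{Mu}, with coefficients mapped to $\B$. Thus all those components are values of one series with terms in $\Y\tp\B$.
\end{parag}

\begin{parag}{\bf Concluding remark.}
The existence, universality, rationality and summability theorems above hold for every pair $(\g,\theta)$. The classification in Corollary \ref{cor:num} does require an invertible constant term. Solutions without this property exist, such as $G+u^{-1}$ with $G^2=0$ for the untwisted equation with the Yang matrix, \cite{G}. We do not classify them. Nor do we treat the trigonometric case, where the question raised in \cite{ALPV} belongs.
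\end{parag}

\end{document}
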